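\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\sR{\mathcal{R}}
\def\sG{\mathcal{G}}
\def\sN{\mathcal{N}}
\def\sE{\mathcal{E}}
\def\one{\mathbf{1}}
\def\OO{\widetilde{O}}
\def\Nn{N_{\mathrm{naive}}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Asymptotic enumeration of $t$-designs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of simple $t$-$(n,k,\lambda)$ designs. These are
the $k$-uniform hypergraphs on $n$ labelled points in which every $t$
points lie in exactly $\lambda$ edges. For all fixed $k>t\ge1$ we find
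this number to within a factor $1+o(1)$ as $n\to\infty$, provided that
$\lambda$ and the index of the complementary design grow faster than
$(\log n)^3$. For $t=2$ the answer is given in closed form. We
conjecture that the general formula holds for every index.
\end{abstract}

\section{Introduction}

Fix integers $1\le t<k$. Call the $k$-subsets of $\{1,\dots,n\}$
\emph{blocks} and the $t$-subsets \emph{faces}. Let $N(n,\lambda)$ be
the number of sets of blocks that cover every face exactly $\lambda$
times. In other words, $N(n,\lambda)$ counts the labelled simple
$t$-$(n,k,\lambda)$ designs, or the $k$-uniform hypergraphs whose
$t$-degrees all equal~$\lambda$. We seek its asymptotic value as
$n\to\infty$, with $\lambda=\lambda(n)$. Put
\begin{gather*}
 D=\binom nt,\quad B=\binom nk,\quad \Delta=\binom{n-t}{k-t},\quad
 p=\frac\lambda\Delta,\quad \Lambda=\lambda(1-p),\\
 r_j=\binom{k-j}{t-j},\quad r=r_0,\quad
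 \mu_j=\binom nj-\binom n{j-1}.
\end{gather*}
Then $rB=D\Delta$, and $\Lambda$ is within a factor $2$ of
$\min\{\lambda,\Delta-\lambda\}$. There are no designs unless $r_j$
divides $\lambda\binom{n-j}{t-j}$ for $0\le j\le t$, in which case
$\lambda$ is called \emph{admissible}.

For $t=1$ the problem is that of counting regular graphs and
hypergraphs. Graphs of high and of low degree were counted by McKay and
Wormald~\cite{MW1,MW2}, and the remaining degrees by Liebenau and
Wormald~\cite{LW}. For hypergraphs see~\cite{GIMM,KLW}.

Much less is known for $t\ge2$. Keevash~\cite{K1} proved that designs of
each fixed index exist for all large admissible orders. In~\cite{K2} he
counted them to within a factor $\exp(o(n^t))$, the upper bound coming
from the entropy method of Linial and Luria~\cite{LL}. Kuperberg, Lovett
and Peled~\cite{KLP} found the asymptotic value of $N(n,\lambda)$ when
$\Lambda\ge n^{Ct}$, for a large absolute constant~$C$. They allow $t$
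and $k$ to grow, but their condition can only be met if $k$ is a large
multiple of~$t$. It excludes triple systems and quadruple systems of
every index, for example.

Here we treat every fixed pair $t,k$, and lower the requirement on
$\Lambda$ from a large power of $n$ to a power of $\log n$. The answer
is stated in terms of
\[
 \Nn(n,\lambda)=\binom\Delta\lambda^{\!D}
   \bigl(p^p(1-p)^{1-p}\bigr)^{(r-1)B}.
\]

\begin{thm}\label{Th:main}
For each $k>t\ge1$ there is a computable polynomial $P_{t,k}(x,y)$ with
rational coefficients, of degree at most $t-1$ in $x$, with the
following property. If $\lambda=\lambda(n)$ is admissible and
$\Lambda/(\log n)^3\to\infty$, then
\[
 N(n,\lambda)=\Nn(n,\lambda)\prod_{j=0}^{t-1}r_j^{\mu_j/2}\,
 \exp\bigl(P_{t,k}(n,1/\Lambda)+O(n^{-1/2})\bigr).
\]
\end{thm}

For balanced incomplete block designs we evaluate the exponent.

\begin{thm}\label{Th:two}
Let $t=2$. Under the conditions of Theorem~\ref{Th:main},
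\[
 N(n,\lambda)=\Nn(n,\lambda)\sqrt{k/2}\,(k-1)^{n/2}
 \exp\bigl(E_k+O(\Lambda^{-1}+n^{-1/2})\bigr),
\]
where
\[
 E_3=\frac n4-\frac1{12},\quad E_4=n+\frac14-\frac n{3\Lambda},\quad
 E_k=\frac{(k-2)(2n+k-1)}4-\frac{(k-2)^2n}{12\Lambda}\ \ (k\ge5).
\]
\end{thm}

We use the multidimensional saddle-point method in the form in which
McKay and McLeod~\cite{MM}, following~\cite{MW1}, applied it to
symmetric integer matrices. The count is written as an integral over a
torus, a change of variables simplifies the integrand near its maxima,
the rest of the torus is discarded, and the result is compared with a
na\"\i ve model. In~\cite{MM} the change of variables is linear, and the
density is restricted so that the integral has little cancellation. In
our problem the cubic terms cause cancellation by a factor that can be
exponential in $n^t/\Lambda$. We therefore use a complex polynomial
change of variables that removes the oscillation, and extend it to a
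deformation of the whole torus.

Several ingredients have precedents. The fixed-point construction in
Lemma~\ref{L:map} is modelled on the perturbative transport maps of
Guionnet and Shlyakhtenko~\cite{GS}. Similar maps, and their use as
complex contours, occur in lattice field theory~\cite{Lu,LY}. The
description of the maxima through the lattice of the inclusion matrix is
that of~\cite{KLP}. Cumulant series of high order were used for regular
graphs by Isaev~\cite{Is}.

Section~\ref{S:int} sets up the integral. Its main part is evaluated in
Section~\ref{S:main} and the remainder is bounded in
Section~\ref{S:conc}. This gives a formula with a growing number of
terms, which Section~\ref{S:proof} reduces to a bounded number.
Theorem~\ref{Th:two} is derived in Section~\ref{S:two}, and
Section~\ref{S:naive} discusses the na\"\i ve model and some exact
values.

We always assume that $n$ is large. Constants, explicit or implied,
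depend only on $t$ and $k$, and $\OO(\,)$ hides a fixed power of
$\log n$. Row and column sums of a matrix are sums of absolute values,
unless written out.

\section{An integral for $N(n,\lambda)$}\label{S:int}

The letter $a$ denotes a face and $b$ a block. Let $A$ be the
$D\times B$ inclusion matrix of faces against blocks, with columns
$\one_b$. For $z\in\C^D$ write $z_b=\sum_{a\subset b}z_a$. Let
$\T=\R/2\pi\Z$, and let $|x|_\circ$ be the distance from $x$ to
$2\pi\Z$.

The number $N(n,\lambda)$ is the coefficient of $\prod_ax_a^\lambda$ in
$\prod_b(1+\prod_{a\subset b}x_a)$. Integrating over circles of radius
$(p/(1-p))^{1/r}$ gives
\begin{equation}\label{E:cauchy}
 N(n,\lambda)=\frac{\bigl(p^p(1-p)^{1-p}\bigr)^{-B}}{(2\pi)^D}
 \int_{\T^D}F(\theta)\,d\theta,
\end{equation}
where
\[
 F(z)=e^{-i\lambda\sum_az_a}\prod_b(1-p+pe^{iz_b})=\prod_b\phi(z_b),
 \qquad \phi(x)=e^{-ipx}(1-p+pe^{ix}).
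\]

Given disjoint sets $T=\{u_1,\dots,u_j\}$ and $T^*=\{u_1^*,\dots,u_j^*\}$
of points, and $J\subseteq\{1,\dots,j\}$, let $T_J$ be obtained from $T$
by replacing $u_s$ with $u_s^*$ for each $s\in J$. We quote three
classical facts: (a) is from~\cite{GJ,W73,W90}, (b) from~\cite{W82} and
(c) from~\cite{GLL,GJ}.

\begin{lem}\label{L:A}
Let $n>k+t$.
\begin{itemize}
\item[(a)] The lattice $A\Z^B$ has index $\prod_{j=0}^tr_j^{\mu_j}$ in
$\Z^D$. It contains $(\lambda,\dots,\lambda)$ if and only if $\lambda$
is admissible.
\item[(b)] The matrix $Q=AA^{\mathsf T}/\Delta$ has eigenvalues
$r_j\omega_j$ with multiplicities $\mu_j$ for $0\le j\le t$, where
$\omega_j=\binom{n-t-j}{k-t}/\Delta=1+O(n^{-1})$.
\item[(c)] The kernel of $A$ is spanned by the signed sums of blocks
$\sum_J(-1)^{|J|}[T_J\cup\beta]$, where $|T|=t+1$ and $\beta$ is a
$(k-t-1)$-set disjoint from $T\cup T^*$.
\end{itemize}
\end{lem}

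The row sums of $Q$ equal $r$. Since $\prod_j(Q-r_j\omega_jI)=0$, the
inverse of $Q$ is a polynomial in $Q$ of degree $t$ with bounded
coefficients. Hence the row and column sums of $Q^{-1}$ are at most a
constant~$\kappa$.

Choose $h=h(n)\to\infty$ with $h\le\log n$ and
$\Lambda\ge h^{10}(\log n)^3$, and define
\[
 m=\lceil h\log n\rceil,\quad \rho=h\sqrt{\log n},\quad
 \ep_0=\frac1{h\rho^3},\quad \ep=\Lambda^{-1/2},\quad
 \delta=\frac{\ep\rho}{4\kappa},\quad \sigma^2=p(1-p).
\]
Note that $\log n=o(m)$, $m=o(\rho^2)$, $\ep\le\ep_0/h$, $\delta=o(1)$
and $\Lambda=\sigma^2\Delta$.

The modulus of $F$ is greatest on the group
$\sG=\{\theta\in\T^D:|\theta_b|_\circ=0\text{ for all }b\}$. This group
is dual to $\Z^D/A\Z^B$. By Lemma~\ref{L:A}(a) it has order
$\prod_jr_j^{\mu_j}$, and $F$ is invariant under translation by it. The
integral will come from the first of the regions
\[
 \sR=\{\theta\in\T^D:|\theta_b|_\circ\le\delta\text{ for all }b\},\qquad
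 \sR_0=\{\theta\in\R^D:|\theta_b|\le\delta\text{ for all }b\}.
\]

\begin{lem}\label{L:boxes}
The region $\sR$ is the disjoint union of the translates of $\sR_0$ by
the elements of~$\sG$.
\end{lem}

\begin{proof}
Let $\theta\in\sR$, and let $x_b\in[-\delta,\delta]$ represent
$\theta_b$. Each alternating sum $\sum_J(-1)^{|J|}x_{T_J\cup\beta}$
arising from Lemma~\ref{L:A}(c) lies in $2\pi\Z$ and is $o(1)$, so it
vanishes. Thus $x=A^{\mathsf T}\theta^0$ for some $\theta^0\in\sR_0$,
and $\theta-\theta^0\in\sG$. The point $\theta^0$ is unique because
$A^{\mathsf T}$ is injective.
\end{proof}

\section{The main part of the integral}\label{S:main}

Let $\kappa_j$ be the $j$th cumulant of a Bernoulli variable with mean
$p$, and define
\[
 \psi(x)=\sigma^{-2}\log\phi(x)+\tfrac12x^2
  =\sum_{j\ge3}\frac{\kappa_j}{\sigma^2}\frac{(ix)^j}{j!},\qquad
 f(\xi)=\frac1{\Delta\ep^2}\sum_b\psi(\ep\xi_b).
\]
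Here $\kappa_j/\sigma^2$ is a polynomial in $p$ of degree $j-2$, which
is multiplied by $(-1)^j$ under $p\mapsto1-p$. Since
$\phi(x)=1+O(\sigma^2|x|^2)$ for $|x|\le1$, the coefficient of $x^j$ in
$\psi$ is $O(1)^j$ uniformly for $0\le p\le1$. For
$\|\xi\|_\infty=O(\rho)$ we have $F(\ep\xi)=g(\xi)$, where
\[
 g(\xi)=\exp\bigl(-\tfrac12\xi^{\mathsf T}Q\xi+f(\xi)\bigr).
\]

For the moment regard $\ep$ and $p\in[0,1]$ as independent parameters.
Let $\E$ be expectation over a centred Gaussian vector $\xi$ with
covariance $Q^{-1}$. Define the formal power series
\begin{equation}\label{E:cdef}
 \log\E e^{f(\xi)}=\sum_{\ell\ge1}c_\ell(p)\,\ep^{2\ell}.
\end{equation}
Odd powers are absent because $f$ is unchanged by
$(\xi,\ep)\mapsto(-\xi,-\ep)$. The Jacobian matrix of a map $v$ is
written~$v'$.

\begin{lem}\label{L:map}
For $0\le p\le1$ and complex $\ep$ with $|\ep|\le\ep_0$, there are a
polynomial map $v:\C^D\to\C^D$ and a number $c(\ep)$ such that the
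following hold for $\|\xi\|_\infty\le\rho/2$.
\begin{itemize}
\item[(a)] We have $\|v\|_\infty=O(1/\rho)$. The row and column sums of
$v'$ are $O(m/\rho^2)$. For each $a$, the moduli of all the entries of
$\partial_av'$ add up to $O(m^2/\rho^3)$.
\item[(b)] $g(\xi+v)\det(I+v')
=\exp\bigl(-\frac12\xi^{\mathsf T}Q\xi+c(\ep)+O(2^{-m}D)\bigr)$.
\item[(c)] The function $c(\ep)$ is analytic and $|c(\ep)|\le D$. Its
Taylor series agrees with~\eqref{E:cdef} up to and including the term in
$\ep^{m-2}$.
\end{itemize}
\end{lem}

\begin{proof}
For a power series $w=\sum_\nu w_\nu\xi^\nu$ put
$\|w\|=\sum_\nu|w_\nu|\rho^{|\nu|}$. This norm is submultiplicative, and
\begin{equation}\label{E:deriv}
 \sum_a\|\partial_aw\|=\rho^{-1}\sum_\nu|\nu|\,|w_\nu|\rho^{|\nu|}.
\end{equation}
Let $\mathcal W$ be the set of polynomials $w$ of degree at most $m$
that are invariant under all permutations of the $n$ points and satisfy
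$w(0)=0$ and $\|w\|\le D$. For $w\in\mathcal W$ define
\begin{gather*}
 u=\sum_\nu w_\nu\xi^\nu/|\nu|,\qquad v=Q^{-1}\nabla u,\\
 \sN(w)=f(\xi+v)-\tfrac12v^{\mathsf T}Qv+\operatorname{tr}\log(I+v').
\end{gather*}
The permutations act transitively on faces, so $\|\partial_au\|$ does
not depend on $a$. By~\eqref{E:deriv} it equals $\|w\|/(D\rho)$. Hence
\begin{equation}\label{E:vbound}
 \|v_a\|=O\Bigl(\frac{\|w\|}{D\rho}\Bigr),\qquad
 \sum_{a'}\|\partial_{a'}v_a\|=O\Bigl(\frac{m\|w\|}{D\rho^2}\Bigr).
\end{equation}
Likewise $\sum_a\|\partial_{a'}v_a\|$ does not depend on $a'$, and
$\sum_{a,a'}\|\partial_{a''}\partial_{a'}v_a\|$ does not depend on
$a''$. Averaging over the free index and using~\eqref{E:deriv}
gives~(a) for every $w\in\mathcal W$.

Since $\xi^{\mathsf T}Qv=\xi\cdot\nabla u=w$, we have
\begin{equation}\label{E:subst}
 g(\xi+v)\det(I+v')=\exp\bigl(-\tfrac12\xi^{\mathsf T}Q\xi+\sN(w)-w\bigr).
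\end{equation}
Suppose that $w$ moves within $\mathcal W$ by a distance $D\eta$. We
have $B/\Delta\le D$ and
$\|\psi'(\ep(\xi_b+v_b))\|=O(|\ep|^2\rho^2)$. So, by~\eqref{E:vbound}
and the linearity of $w\mapsto v$, the three terms of $\sN(w)$ move by
\[
 O(\ep_0\rho D\eta),\qquad O(\rho^{-2}D\eta),\qquad
 D\eta\sum_{s\ge1}O(m/\rho^2)^s
\]
respectively. Each of these is $o(D\eta)$. Also
$\|\sN(0)\|=O(D\ep_0\rho^3)=o(D)$. Therefore $\|\sN(w)\|\le D$ on
$\mathcal W$, and the map taking $w$ to the part of $\sN(w)$ of degrees
$1,\dots,m$ is a contraction of~$\mathcal W$.

Let $w$ be its fixed point and let $c(\ep)$ be the constant term of
$\sN(w)$. Then $\sN(w)-w-c(\ep)$ has norm at most $D$, and all its terms
have degree greater than $m$. With~\eqref{E:subst} this proves~(b).

The iterates starting from $w=0$ are analytic in $\ep$, vanish at
$\ep=0$, and converge uniformly. By induction, the coefficient of
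$\ep^j$ in each iterate, and in its image under $\sN$, has degree at
most $j+2$ in $\xi$. The same is then true of the limit, so
$\sN(w)-w-c(\ep)$ is divisible by $\ep^{m-1}$. Finally, Piola's identity
gives
\[
 \frac{\partial}{\partial s}\bigl(g(\xi+sv)\det(I+sv')\bigr)
 =\operatorname{div}\bigl(g(\xi+sv)\operatorname{adj}(I+sv')\,v\bigr).
\]
Each coefficient of this as a series in $\ep$ is a polynomial times a
Gaussian. Integrating the coefficients over $\xi\in\R^D$ and
$0\le s\le1$ shows that $\E e^{\sN(w)-w}=\E e^f$ as formal series. This
proves~(c).
\end{proof}

Now return to $\ep=\Lambda^{-1/2}$. Take a smooth $2\pi$-periodic real
function $\chi$ with $|\chi|\le2\delta$, $|\chi'|\le1$, and $\chi(x)=x$
for $|x|\le\delta$. Applying $\chi$ coordinatewise, define
\[
 \zeta(\theta)=\frac1{\ep\Delta}Q^{-1}A\,\chi(A^{\mathsf T}\theta),\qquad
 z(\theta)=\theta+\ep\,v(\zeta(\theta)),\qquad
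 \widetilde F(\theta)=F(z(\theta))\det z'(\theta).
\]
Then $\|\zeta\|_\infty\le\rho/2$ everywhere, and $\zeta=\theta/\ep$ on
$\sR_0$. The holomorphic form $F(z)\,dz$ on $(\C/2\pi\Z)^D$ is closed,
and $z$ is homotopic to the inclusion of $\T^D$. By Stokes' theorem,
\begin{equation}\label{E:stokes}
 \int_{\T^D}F=\int_{\T^D}\widetilde F.
\end{equation}

\begin{thm}\label{Th:box}
Let $L=\lfloor m/2\rfloor-1$. Under the conditions of
Theorem~\ref{Th:main}, both $\int_\sR\widetilde F$ and
$\int_\sR|\widetilde F|$ have the form
\[
 \Bigl(\frac{2\pi}\Lambda\Bigr)^{D/2}
 \prod_{j=0}^t\Bigl(\frac{r_j}{\omega_j}\Bigr)^{\mu_j/2}
 \exp\Bigl(\sum_{\ell=1}^Lc_\ell(p)\Lambda^{-\ell}+O(n^{-1})\Bigr).
\]
\end{thm}

\begin{proof}
The function $\widetilde F$ is $\sG$-invariant. By Lemma~\ref{L:boxes}
we may integrate over $\sR_0$ and multiply by $|\sG|$. On $\sR_0$,
$\widetilde F(\ep\xi)$ is given by Lemma~\ref{L:map}(b). Each Gaussian
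variable $\xi_b$ has bounded variance, so $\ep\xi\notin\sR_0$ with
probability at most $Be^{-\Omega(\rho^2)}=O(n^{-1})$. By
Lemma~\ref{L:map}(c) and Cauchy's inequality, $c(\ep)$ differs from the
displayed sum by $O(Dh^{1-m})$. Lemma~\ref{L:A}(b) supplies $\det Q$.
\end{proof}

\section{Concentration of the integral}\label{S:conc}

We bound $|\widetilde F|$ by a positive function that agrees with it on
$\sR$, and then treat that function as a probability density. For
complex $x$ with $|\operatorname{Im}x|\le\delta/10$, put
\[
 U(x)=\min\bigl\{\delta^2,\,-\sigma^{-2}\log|\phi(x)|\bigr\}.
\]

\begin{lem}\label{L:U}
The function $U$ is $2\pi$-periodic, with Lipschitz constant
$O(\delta)$. We have $|\phi(x)|\le e^{-\sigma^2U(x)}$, with equality if
$|\operatorname{Re}x|_\circ\le1.2\,\delta$. For real $x$, $U(x)$ lies
between two positive constant multiples of $\min\{|x|_\circ,\delta\}^2$.
\end{lem}

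\begin{proof}
Write $x=x_1+ix_2$ with $|x_1|\le\pi$. If $|x_1|\le3\delta$, then
$-\sigma^{-2}\log|\phi(x)|=\operatorname{Re}(\frac12x^2-\psi(x))$, and
the claims follow from the bounds on $\psi$. If $|x_1|\ge2\delta$, use
\[
 |\phi(x)|^2=\phi(ix_2)^2\bigl(1-2\tilde\sigma^2(1-\cos x_1)\bigr),
 \qquad
 \tilde\sigma^2=\frac{\sigma^2e^{-x_2}}{(1-p+pe^{-x_2})^2}\sim\sigma^2.
\]
It gives
$-\sigma^{-2}\log|\phi(x)|\ge(1-o(1))(1-\cos2\delta)-x_2^2>\delta^2$, so
$U(x)=\delta^2$ in this range.
\end{proof}

In particular $U(\sum_s\pm x_s)=O(\sum_sU(x_s))$ for any bounded number
of real terms.

Let $s_b=z_b(\theta)-\theta_b$. By Lemma~\ref{L:map}(a),
$s_b=O(\ep/\rho)=o(\delta)$. Also
\[
 z'=I+v'(\zeta)Y,\qquad
 Y=\Delta^{-1}Q^{-1}A\operatorname{diag}(\chi'(\theta_b))A^{\mathsf T}.
\]
The row and column sums of $Y$ are bounded, so those of $v'Y$ are $o(1)$
and $\det z'\ne0$. Define $G$ and $R$ by
\[
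 G(\theta)=|\det z'|\exp\Bigl(-\sigma^2\sum_bU(\theta_b+s_b)\Bigr)
 =\exp\Bigl(R(\theta)-\sigma^2\sum_bU(\theta_b)\Bigr).
\]
Then $|\widetilde F|\le G$, with equality on $\sR$.

\begin{lem}\label{L:R}
An arbitrary change in one coordinate $\theta_a$ changes $R$ by $O(m)$.
\end{lem}

\begin{proof}
Only $\Delta$ of the sums $\theta_b$ change. Hence $\zeta$ changes by
$O(\rho)$ in $\ell^1$-norm, and $Y$ changes by $O(1)$ in entrywise
$\ell^1$-norm. By Lemma~\ref{L:map}(a), $v(\zeta)$ changes by
$O(m/\rho)$ and $v'(\zeta)$ by $O(m^2/\rho^2)=O(m)$ in these norms. So
$z'$ changes by $O(m)$. Every matrix on the segment between the old and
new values of $z'$ has an inverse with entries of modulus at most $2$.
Therefore $\log|\det z'|$ changes by $O(m)$.

The rest of $R$ is $\sigma^2\sum_b(U(\theta_b)-U(\theta_b+s_b))$. The
blocks containing $a$ contribute
$O(\sigma^2\Delta\,\delta\,\ep/\rho)=O(1)$, both before and after the
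change. For the other blocks only $s_b$ changes, and these changes add
up to $O(\ep\Delta m/\rho)$. Their effect is
$O(\sigma^2\delta\,\ep\Delta m/\rho)=O(m)$.
\end{proof}

\begin{thm}\label{Th:conc}
Under the conditions of Theorem~\ref{Th:main},
\[
 \int_{\T^D\setminus\sR}|\widetilde F|=O(n^{-1})\int_\sR|\widetilde F|.
\]
\end{thm}

\begin{proof}
Let $\theta\in\T^D$ be random with density proportional to $G$. It is
enough to show that $\theta\in\sR$ with probability $1-O(n^{-1})$. For a
set $T$ of at most $k$ points define
\[
 \sE_T=\Lambda\avg_{b\supseteq T}U(\theta_b).
\]
We prove by induction on $j=0,\dots,k$ that there is a constant $C_j$
such that, with probability $1-O(n^te^{-m})$,
\begin{equation}\label{E:Hj}
 \sE_T\le C_jm\quad\text{whenever }|T|\le j.
\end{equation}
For $j=k$ this gives $U(\theta_b)=O(m\ep^2)=o(\delta^2)$ for every
block, and so $\theta\in\sR$.

Fix $T$ with $|T|=j$. Let $T^*$ be a $j$-set and $\beta$ a $(k-j)$-set,
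with $T,T^*,\beta$ disjoint. Then
\begin{equation}\label{E:oct}
 \sum_J(-1)^{|J|}\theta_{T_J\cup\beta}
 =\sum_{\substack{\tau\subseteq\beta\\|\tau|=t-j}}\
  \sum_J(-1)^{|J|}\theta_{T_J\cup\tau},
\end{equation}
because a face that misses some pair $\{u_s,u_s^*\}$ cancels from the
left side.

Choose $T^*$, its ordering, and $\beta$ uniformly at random. Then
$T_J\cup\beta$ is uniform among the blocks that meet $T$ exactly in
$T\cap T_J$, and these are at least half of the blocks containing
$T\cap T_J$. So, for any $\theta$ that satisfies~\eqref{E:Hj} for $j-1$,
\begin{equation}\label{E:lower}
 \Lambda\avg_{T^*,\,\beta}\sum_{J\ne\emptyset}U(\theta_{T_J\cup\beta})
 =O(m).
\end{equation}
If $j>t$, the right side of~\eqref{E:oct} is empty. Then~\eqref{E:lower}
gives $\sE_T=O(m)$ at once.

Now suppose that $j\le t$. Call the $d=\binom{n-j}{t-j}$ coordinates
$\theta_a$ with $a\supseteq T$ \emph{free}. If~\eqref{E:Hj} holds for
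$j-1$, we claim that the free coordinates can be reassigned so that
$\sE_T\le C'm$ for a suitable constant $C'$. For $j=0$, set them all to
zero. Otherwise fix a choice of $T^*$ for which the average over $\beta$
in~\eqref{E:lower} is no larger than the full average. For each
$(t-j)$-set $\tau$ disjoint from $T\cup T^*$, choose
$\theta_{T\cup\tau}$ so that the inner sum on the right
of~\eqref{E:oct} vanishes. This does not alter any term with
$J\ne\emptyset$. By~\eqref{E:oct}, the blocks that avoid $T^*$ now
contribute $O(m)$ to $\sE_T$. The remaining blocks contribute
$O(\Lambda\delta^2/n)=o(1)$. This proves the claim.

The existence of such an assignment depends only on the coordinates that
are not free. Condition on any values of these for which it exists.
Since $\sigma^2\sum_{b\supseteq T}U(\theta_b)=d\,\sE_T/r_j$, the
conditional density of the free coordinates is proportional to
$\exp(R-d\,\sE_T/r_j)$. By Lemma~\ref{L:R}, $R$ varies by $O(md)$. On a
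cube of side $\ep$ around the assignment we have
$\sE_T\le C'm+O(\Lambda\delta\ep)=O(m)$. Comparing with this cube, the
conditional probability that $\sE_T>C_jm$ is at most
\[
 (2\pi/\ep)^d\exp\bigl(O(md)-C_jmd/r_j\bigr),
\]
where the implied constant does not depend on $C_j$. As
$\log(1/\ep)=O(\log n)$, this is less than $e^{-m}$ when $C_j$ is large
enough. Summing over $T$ completes the induction.
\end{proof}

\section{Proof of Theorem~\ref{Th:main}}\label{S:proof}

We first divide by $\Nn$. Let $\sum_{\ell\ge1}S_\ell x^{-\ell}$ be the
Stirling series for $\log(x!\,e^xx^{-x}/\sqrt{2\pi x})$. Thus
$S_1=\frac1{12}$, $S_2=0$ and $|S_\ell|\le\ell!$, and the error of a
truncation is bounded by the first nonzero term omitted. Since
$\Lambda=\lambda(1-p)=(\Delta-\lambda)p$, we obtain
\[
 \binom\Delta\lambda p^\lambda(1-p)^{\Delta-\lambda}
 =\frac1{\sqrt{2\pi\Lambda}}\exp\Bigl(\sum_{\ell=1}^L
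 S_\ell\frac{\sigma^{2\ell}-p^\ell-(1-p)^\ell}{\Lambda^\ell}
 +O(n^{-t-1})\Bigr).
\]
The polynomial $c_\ell(p)$ has degree at most $2\ell$ and is symmetric
under $p\mapsto1-p$. So we can define $\gamma_{\ell,j}$ by
\begin{equation}\label{E:gamma}
 c_\ell(p)-DS_\ell\bigl(\sigma^{2\ell}-p^\ell-(1-p)^\ell\bigr)
 =\sum_{j=0}^\ell\gamma_{\ell,j}\sigma^{2j}.
\end{equation}

Each $\gamma_{\ell,j}$ is a computable rational function of $n$ over
$\mathbb Q$. This follows from Wick's formula, because the covariances
$\E\xi_b\xi_{b'}$ are rational functions of $n$ determined by
$|b\cap b'|$, and the number of tuples of blocks with given intersection
sizes is a polynomial in~$n$.

For $\ell\le L$, Lemma~\ref{L:map}(c) shows that~\eqref{E:gamma} is
$O(D\ep_0^{-2\ell})$ throughout $0\le\sigma^2\le\frac14$. A polynomial
of degree $\ell$ bounded by $1$ on this interval has coefficients
$O(1)^\ell$. Hence
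\begin{equation}\label{E:crude}
 |\gamma_{\ell,j}|\le D\,O(\ep_0^{-2})^\ell.
\end{equation}
Equations \eqref{E:cauchy} and~\eqref{E:stokes}, with
Theorems~\ref{Th:box} and~\ref{Th:conc}, now give
\begin{equation}\label{E:series}
 \log\frac{N(n,\lambda)}{\Nn(n,\lambda)}
 =\sum_{j=0}^t\frac{\mu_j}2\log\frac{r_j}{\omega_j}
 +\sum_{\ell=1}^L\sum_{j=0}^{\min\{\ell,t\}}
  \frac{\gamma_{\ell,j}}{\Delta^j\Lambda^{\ell-j}}+\OO(n^{-1}).
\end{equation}
The terms with $j>t$ have been absorbed into the error
using~\eqref{E:crude}, $\Delta\ge n-t$ and $\Lambda\ep_0^2\to\infty$.

It remains to show that only boundedly many values of $\ell$ matter. We
do this by expanding about $p=0$, where
$\psi(x)=e^{ix}-1-ix+\frac12x^2$. Treat $y=\ep^2$ as a formal variable
and put $\theta=\ep\xi$. With $f$ taken at $p=0$, define
\[
 \langle H\rangle=\E(He^f)/\E e^f,\qquad
 M(\alpha)=\langle e^{i\alpha\cdot\theta}\rangle\quad(\alpha\in\C^D).
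\]
Integration by parts in $\xi_a$ gives
\begin{equation}\label{E:M}
 (1-y\alpha_a)M(\alpha)=\avg_{b\supset a}M(\alpha+\one_b).
\end{equation}
In particular $M(\one_b)=1$, by symmetry.

Let $q(x)=\prod_{s=0}^{x-1}(1-sy)$. Its coefficients as a series in $y$
are polynomials in $x$, and this defines $q(x)$ for complex $x$. By
Faulhaber's formula,
$q'(0)=\frac12y-\sum_\ell\ell S_\ell y^{\ell+1}$. Define
\[
 W(\alpha)=M(\alpha)\Big/\prod_aq(\alpha_a)=\sum_{j\ge0}W_j(\alpha)y^j.
\]
Then $W_0=1$, and for $j\ge1$ the polynomial $W_j$ has degree at most
$2j$ and vanishes at the origin. Equation~\eqref{E:M} becomes
\begin{equation}\label{E:W}
 W(\alpha)=\avg_{b\supset a}\,W(\alpha+\one_b)
 \prod_{a'\subset b,\ a'\ne a}(1-y\alpha_{a'}).
\end{equation}

Let $|\cdot|_*$ be the maximum modulus on
$\{\alpha\in\C^D:\|\alpha\|_1\le m^2\}$. Put $X_0=1$ and
$X_j=m^2\max_a|\partial_aW_j|_*$ for $j\ge1$, so that $|W_j|_*\le X_j$.

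\begin{lem}\label{L:W}
For $1\le j\le m$ we have $X_j\le n^{-j/(2r)}$ and $X_j=\OO(n^{-1})$. If
also $j>t$, then $X_j=\OO(n^{-2})$.
\end{lem}

\begin{proof}
Let $H$ be a polynomial of degree at most $2m$. Restricting to complex
lines through the origin shows that $|H|\le(1+1/m)^{2m}|H|_*$ for
$\|\alpha\|_1\le m^2+m$. By Cauchy's inequality,
$H(\alpha+s\one_b)=H(\alpha)+O(|H|_*/m)$ for $\|\alpha\|_1\le m^2$ and
$0\le s\le1$. Applied to the derivatives of $W_j$, this gives
\[
 \avg_{b\supset a}\bigl(W_j(\alpha+\one_b)-W_j(\alpha)\bigr)
 =(Q\nabla W_j(\alpha))_a+O(X_j/m^3).
\]
A random block through $a$ contains $s\ge1$ other given faces with
probability $O(n^{-\nu(s)})$, where $\nu(s)=1$ for $s\le t$ and
$\nu(s)=2$ for $s>t$. Indeed, a $(t+1)$-set containing $a$ has only $t$
other faces.

Take the coefficient of $y^j$ in~\eqref{E:W} and multiply by $Q^{-1}$.
The error $O(X_j/m^3)$ is absorbed on the left, leaving
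\[
 X_j\le K\max_{1\le s\le\min\{j,r-1\}}n^{-\nu(s)}X_{j-s},\qquad
 K=O(m^{2r+2}).
\]
By induction $X_j\le(K/n)^{\lceil j/(r-1)\rceil}$, which proves the
first two bounds. If $j>t$, then every term has $\nu(s)=2$ or
$j-s\ge1$, and the third bound follows.
\end{proof}

\begin{lem}\label{L:gamma}
Let $1\le\ell\le L$.
\begin{itemize}
\item[(a)] $\gamma_{\ell,0}=\OO(n^{t-1})$, and
$\gamma_{\ell,0}=\OO(n^{t-2})$ if $\ell\ge t$.
\item[(b)] There is a constant $C$ such that
$\gamma_{\ell,j}=O(n^{C-\ell/(2r)})$ for $j\le t\le\ell$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\ep\,\partial f/\partial\ep=\xi\cdot\nabla f-2f$, and
integration by parts gives
$\langle\xi\cdot\nabla f\rangle=\langle\xi^{\mathsf T}Q\xi\rangle-D$.
Using $M(\one_b)=1$, we find
\[
 \sum_\ell\ell c_\ell(0)y^\ell
 =-\frac D2-\frac1{y\Delta}\sum_b\langle e^{i\theta_b}-1-i\theta_b\rangle
 =-\frac D2+\frac1y\sum_a\partial_aM(0).
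\]
Now $\partial_aM(0)=\partial_aW(0)+q'(0)$ and
$\gamma_{\ell,0}=c_\ell(0)+DS_\ell$. Therefore
\[
 \ell\gamma_{\ell,0}=\sum_a\partial_aW_{\ell+1}(0).
\]
Lemma~\ref{L:W} gives~(a), and also the case $j=0$ of~(b).

For $j\ge1$, fix $n$ and integrate
$\exp\bigl((yp\Delta)^{-1}\sum_b\log\phi(\theta_b)\bigr)$ over a small
fixed box about the origin. As $y\to0^+$, Laplace's method expands this
integral uniformly for complex $p$ near $0$. The expansion is the
Gaussian factor times the exponential of~\eqref{E:cdef}, with $\ep^2$
replaced by $y/(1-p)$. Dividing by the integral at $p=0$ gives the
following identity of formal series in $p$ and $y$:
\begin{multline}\label{E:compare}
 -\frac D2\log(1-p)
 +\sum_\ell y^\ell\Bigl(\frac{c_\ell(p)}{(1-p)^\ell}-c_\ell(0)\Bigr)\\
 =\log\Bigl\langle\exp\Bigl(\frac1{y\Delta}\sum_b\sum_{s\ge2}
 \frac{(-p)^{s-1}}s(e^{i\theta_b}-1)^s\Bigr)\Bigr\rangle.
\end{multline}
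For $1\le j\le t$, the coefficient of $p^j$ on the right is a linear
combination, of total weight $O(D^t)$, of terms
$y^{-s}M(\alpha^{(1)})\cdots M(\alpha^{(s')})$. Here $s,s'\le t$, and
each argument of $M$ is a sum of at most $2t$ columns of $A$. For such
an argument, $\prod_aq(\alpha_a)$ is a polynomial in $y$ with bounded
degree and coefficients. By Lemma~\ref{L:W}, the coefficient of
$p^jy^\ell$ in~\eqref{E:compare} is $O(n^{O(1)-\ell/(2r)})$.

On the other hand, \eqref{E:gamma} gives
\begin{equation}\label{E:tri}
 \frac{c_\ell(p)}{(1-p)^\ell}\equiv
 -DS_\ell+\sum_j\gamma_{\ell,j}\,p^j(1-p)^{j-\ell}\pmod{p^{\ell+1}}.
\end{equation}
Comparing coefficients gives a triangular system for
$\gamma_{\ell,0},\dots,\gamma_{\ell,t}$, with unit diagonal and entries
$O(\ell^t)=\OO(1)$. Part~(b) follows.
\end{proof}

By Lemma~\ref{L:gamma}(b), there is a constant $\ell_0$ such that the
terms of~\eqref{E:series} with $\ell>\ell_0$ add up to $O(n^{-1})$. Each
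remaining coefficient $\gamma_{\ell,j}/\Delta^j$ is a fixed rational
function of $n$. It is $\OO(n^{t-1})$, by Lemma~\ref{L:gamma}(a) if
$j=0$ and by~\eqref{E:crude} otherwise. So it differs by $O(n^{-1})$
from a rational polynomial of degree at most $t-1$. The same is true of
each $\mu_j\log\omega_j$. Collecting these polynomials defines
$P_{t,k}$. Since $r_t=1$, Theorem~\ref{Th:main} follows. \qed

\section{Proof of Theorem~\ref{Th:two}}\label{S:two}

Let $t=2$. Only fixed values of $\ell$ now occur in~\eqref{E:series}. By
rationality, the bounds already proved become $\gamma_{\ell,j}=O(n^2)$,
and $\gamma_{\ell,0}=O(1)$ for $\ell\ge2$. Thus, up to the stated error,
only $\gamma_{1,0}$ and $\gamma_{1,1}$ contribute when $k\ge4$. When
$k=3$ we also need $\gamma_{2,2}$ and the coefficients
$\gamma_{\ell,1}$.

Since $\omega_1=\frac{n-k}{n-2}$ and
$\omega_2=\frac{(n-k)(n-k-1)}{(n-2)(n-3)}$, the first sum
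in~\eqref{E:series} is
\begin{equation}\label{E:det}
 \log\bigl(\sqrt{k/2}\,(k-1)^{n/2}\bigr)
 +\tfrac14(k-2)(2n+k-1)+O(n^{-1}).
\end{equation}

The covariance matrix $\Gamma=A^{\mathsf T}Q^{-1}A$ of the $\xi_b$ is
$\Delta$ times an orthogonal projection of rank $D$ that fixes constant
vectors. Hence $\Gamma_{bb}=r$ and $\sum_{b'}\Gamma_{bb'}=\Delta$.
Writing $V_s=\Delta^{-2}\sum_{b,b'}\Gamma_{bb'}^s$, we also have
$V_2=D$.

Let $Z$ be the incidence matrix of points against faces, and let
$\mathbf J$ be the all-ones matrix. On the three eigenspaces of $Q$, the
matrix $Z^{\mathsf T}Z$ has eigenvalues $2n-2$, $n-2$ and $0$. So
$Q^{-1}=x_2I+x_1Z^{\mathsf T}Z+x_0\mathbf J$, where
\[
 x_2=1+\frac{2(k-2)}n+O(n^{-2}),\quad
 x_1=-\frac{k-2}{(k-1)n}+O(n^{-2}),\quad x_0=O(n^{-2}).
\]
If $|b\cap b'|=j$, then
$\Gamma_{bb'}=\binom j2x_2+j(k-1)^2x_1+r^2x_0$. For each $b$ there are
$\binom kj\binom{n-k}{k-j}$ such blocks $b'$. The values $j=2$ and $j=3$
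contribute $1-7(k-2)^2/n$ and $9(k-2)^2/n$ to $V_3/D$, with error
$O(n^{-2})$, and the other values contribute $O(n^{-2})$. Treating $V_4$
in the same way, we get
\[
 V_3=D+(k-2)^2n+O(1),\qquad V_4=D+O(n).
\]

Since $\kappa_3^2=\sigma^4(1-4\sigma^2)$ and
$\kappa_4=\sigma^2(1-6\sigma^2)$, Wick's formula gives
\[
 c_1=\tfrac1{24}(1-6\sigma^2)\,3rD-\tfrac1{72}(1-4\sigma^2)(9rD+6V_3).
\]
Therefore
\begin{equation}\label{E:first}
 \gamma_{1,0}=-\tfrac1{12}(k-2)^2n+O(1),\qquad
 \gamma_{1,1}=-\tfrac14(r-1)D+\tfrac13(k-2)^2n+O(1).
\end{equation}
Up to $O(n^{-1})$, the ratio $\gamma_{1,1}/\Delta$ equals $0$ for
$k\ge5$, $-\frac54$ for $k=4$, and $-\frac14n+\frac1{12}$ for $k=3$.
Together with~\eqref{E:det}, this proves the theorem for $k\ge4$.

Now let $k=3$. The coefficient of $p$ in~\eqref{E:compare}, combined
with~\eqref{E:tri}, gives
\[
 \frac D2+\sum_\ell(\gamma_{\ell,1}+\ell\gamma_{\ell,0})y^\ell
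 =\frac D{6y}\bigl(1-(1-y)^3W(2\cdot\one_b)\bigr).
\]
By Lemma~\ref{L:W} and rationality, $\gamma_{2,1}=\frac16D+O(n)$, and
$\gamma_{\ell,1}=O(n)$ for $\ell\ge3$. Thus
$\gamma_{2,1}/(\Delta\Lambda)$ cancels $\gamma_{1,0}/\Lambda$ up to
$O(\Lambda^{-1})$, and the terms with $\ell\ge3$ are $O(\Lambda^{-1})$.

To find $\gamma_{2,2}$, evaluate~\eqref{E:gamma} at $p=\frac12$. There
$\psi(x)=-x^4/48-x^6/720-\cdots$, so
\[
 \gamma_{2,0}+\frac{\gamma_{2,1}}4+\frac{\gamma_{2,2}}{16}
 =c_2(\tfrac12)
 =-\frac{15r^2D}{720}+\frac{72r^2V_2+24V_4}{2\cdot48^2}
 =-\frac D{24}+O(n).
\]
Hence $\gamma_{2,2}/\Delta^2=-\frac23+O(n^{-1})$, and
\[
 E_3=\frac{n+1}2-\frac n4+\frac1{12}-\frac23=\frac n4-\frac1{12}.
\]
This completes the proof. \qed

\section{The na\"\i ve model and exact values}\label{S:naive}

Choose each block independently with probability $p$. Every design of
index $\lambda$ has $pB$ blocks, so each occurs with probability
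$(p^p(1-p)^{1-p})^B$. A given face is covered exactly $\lambda$ times
with probability $\binom\Delta\lambda p^\lambda(1-p)^{\Delta-\lambda}$.
If these $D$ events were independent, the number of designs would be
exactly $\Nn(n,\lambda)$.

For the matrices of~\cite{MM}, the corresponding estimate is wrong only
by a constant factor. For designs, Theorem~\ref{Th:main} shows that the
logarithm of the correction is $O(n^{t-1})$, although there are
$\Theta(n^t)$ constraints. For triple systems the correction is
asymptotic to
\begin{equation}\label{E:triple}
 \sqrt{3/2}\;2^{n/2}e^{n/4-1/12},
\end{equation}
which does not depend on the index.

Steiner triple systems have $\lambda=1$ and lie outside our range. Even
so, the exact counts (see~\cite{HO,KO}) are close to the product of
$\Nn$ and~\eqref{E:triple}.
\begin{center}
\begin{tabular}{c|ccc}
$n$&15&19&21\\\hline
$N(n,1)$&$6.03\times10^{13}$&$1.35\times10^{27}$&$7.56\times10^{35}$\\
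exact/estimate&1.13&1.11&1.11
\end{tabular}
\end{center}
A constant discrepancy is to be expected, since~\eqref{E:triple} omits
the terms of $P_{2,3}$ that are $O(\Lambda^{-1})$. This suggests the
following statement, which we have not proved.

\begin{conjecture}
For fixed $k>t\ge1$, the formula of Theorem~\ref{Th:main} holds with
error term $o(1)$ uniformly over all admissible $\lambda$ with
$0<\lambda<\Delta$.
\end{conjecture}

\section{Concluding remarks}

For fixed $t$ and $k$, we have found the asymptotic number of simple
$t$-designs for all indices except a polylogarithmic number at each end
of the range. Bounded index is beyond the present method. The map in
Lemma~\ref{L:map} must be defined on a box of radius larger than
$\sqrt{\log n}$, and it requires $\ep\rho^3$ to be small. These two
demands account for the condition on~$\Lambda$.

The argument uses the symmetry of the problem, the bound on $Q^{-1}$,
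and the relations~\eqref{E:oct}. These have analogues for orthogonal
arrays and for multidimensional tables with constant line sums, so we
expect that the method can be adapted to count those as well.

\begin{thebibliography}{99}\small

\bibitem{GLL} R.~L. Graham, S.-Y.~R. Li and W.-C.~W. Li, On the
structure of $t$-designs, \emph{SIAM J. Algebraic Discrete Methods}
\textbf{1} (1980).

\bibitem{GJ} J.~E. Graver and W.~B. Jurkat, The module structure of
integral designs, \emph{J. Combin. Theory Ser. A} \textbf{15} (1973).

\bibitem{GIMM} C. Greenhill, M. Isaev, T. Makai and B.~D. McKay, Degree
sequences of sufficiently dense random uniform hypergraphs,
\emph{Combin. Probab. Comput.} \textbf{32} (2023).

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, Free monotone transport,
\emph{Invent. Math.} \textbf{197} (2014).

\bibitem{HO} D. Heinlein and P.~R.~J. \"Osterg\aa rd, Enumerating
Steiner triple systems, \emph{J. Combin. Des.} \textbf{31} (2023).

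\bibitem{Is} M. Isaev, A tail bound for cumulant series for complex
functions of independent random variables, preprint (2025).

\bibitem{KLW} N. Kam\v cev, A. Liebenau and N. Wormald, Asymptotic
enumeration of hypergraphs by degree sequence, \emph{Adv. Comb.} (2022).

\bibitem{KO} P. Kaski and P.~R.~J. \"Osterg\aa rd, The Steiner triple
systems of order 19, \emph{Math. Comp.} \textbf{73} (2004).

\bibitem{K1} P. Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{K2} P. Keevash, Counting designs, \emph{J. Eur. Math. Soc.}
\textbf{20} (2018).

\bibitem{KLP} G. Kuperberg, S. Lovett and R. Peled, Probabilistic
existence of regular combinatorial structures, \emph{Geom. Funct. Anal.}
\textbf{27} (2017).

\bibitem{LY} S. Lawrence and Y. Yamauchi, Normalizing flows and the
real-time sign problem, \emph{Phys. Rev. D} \textbf{103} (2021).

\bibitem{LW} A. Liebenau and N. Wormald, Asymptotic enumeration of
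graphs by degree sequence, and the degree sequence of a random graph,
\emph{J. Eur. Math. Soc.} \textbf{26} (2024).

\bibitem{LL} N. Linial and Z. Luria, An upper bound on the number of
Steiner triple systems, \emph{Random Structures Algorithms} \textbf{43}
(2013).

\bibitem{Lu} M. L\"uscher, Trivializing maps, the Wilson flow and the
HMC algorithm, \emph{Comm. Math. Phys.} \textbf{293} (2010).

\bibitem{MM} B.~D. McKay and J.~C. McLeod, Asymptotic enumeration of
symmetric integer matrices with uniform row sums, \emph{J. Aust. Math.
Soc.} \textbf{92} (2012).

\bibitem{MW1} B.~D. McKay and N.~C. Wormald, Asymptotic enumeration by
degree sequence of graphs of high degree, \emph{European J. Combin.}
\textbf{11} (1990).

\bibitem{MW2} B.~D. McKay and N.~C. Wormald, Asymptotic enumeration by
degree sequence of graphs with degrees $o(n^{1/2})$,
\emph{Combinatorica} \textbf{11} (1991).

\bibitem{W73} R.~M. Wilson, The necessary conditions for $t$-designs are
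sufficient for something, \emph{Utilitas Math.} \textbf{4} (1973).

\bibitem{W82} R.~M. Wilson, Incidence matrices of $t$-designs,
\emph{Linear Algebra Appl.} \textbf{46} (1982).

\bibitem{W90} R.~M. Wilson, A diagonal form for the incidence matrices
of $t$-subsets vs.\ $k$-subsets, \emph{European J. Combin.} \textbf{11}
(1990).

\end{thebibliography}

\end{document}
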